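\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Ball}{\mathbb B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\tW}{\widetilde W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}

\title[Strong uniqueness from every initial condition]{Strong uniqueness from every initial condition for SDEs in Hilbert spaces with measurable drift}
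\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stochastic differential equations on a Hilbert space, driven by cylindrical noise, whose drift consists of a linear part, the subdifferential of a convex function $V$ and a Borel vector field $B$. For bounded $B$, Da Prato, Flandoli, R\"ockner and Veretennikov obtained pathwise uniqueness for almost every initial condition, under conditions on $V$ and its first two derivatives. We prove it for every initial condition and without these conditions. Moreover, among solutions along which $B$ is square integrable in time, $B$ has to be bounded only near the starting point. If $V=0$, even this is unnecessary: for an arbitrary Borel drift, such solutions are strong and pathwise unique. The last result appears to be new in finite dimensions too, and its exponent $2$ is optimal. The proofs rest on a dimension-free energy estimate for a matrix-valued Kolmogorov equation. Applications include reaction--diffusion equations and the reflected stochastic heat equation.
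\end{abstract}

\maketitle

\section{Introduction}

Let $H$ be a separable Hilbert space with inner product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|$. On a time interval $[0,T]$ we study the SDE
\begin{equation}\label{SDE}
dX_t\in\bigl(AX_t-\partial V(X_t)+B(t,X_t)\bigr)\,dt+dW_t,\qquad X_0=z,
\end{equation}
under the following standing hypotheses.

\smallskip
(H1) $A$ is self-adjoint, $A\le-\omega I$ for some $\omega>0$, and $A^{-1}$ has finite trace.

(H2) $V\colon H\to(-\infty,+\infty]$ is convex, proper, lower semicontinuous and bounded below. Its subdifferential is denoted by $\partial V$.

(H3) $B\colon[0,T]\times H\to H$ is Borel measurable.

(H4) $W$ is a cylindrical Brownian motion in $H$ with respect to a normal filtration $(\cF_t)$ on a probability space $(\Omega,\cF,P)$.
\smallskip

We fix an orthonormal basis $(e_k)$ with $Ae_k=-\lambda_ke_k$ and write $x^k=\langle x,e_k\rangle$. Thus $W$ is a sequence of independent real Brownian motions $W^k$. The centered Gaussian measure with covariance $-\frac12A^{-1}$ is denoted by $\gamma$.

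\begin{definition}\label{def}
A \emph{solution} of \eqref{SDE} consists of a filtered space and a process $W$ as in (H4), a continuous adapted process $X$ in $H$ with $X_0=z$, and a progressively measurable process $\xi$ in $H$, such that almost surely:
\begin{enumerate}
\item[(i)] $\xi_t\in\partial V(X_t)$ for a.e.\ $t$, and $\int_s^T|\xi_t|\,dt<\infty$ for every $s>0$;
\item[(ii)] $\int_0^T|B(t,X_t)|^2\,dt<\infty$;
\item[(iii)] for all $k$ and all $0<s\le t\le T$,
\[
X^k_t-X^k_s=\int_s^t\bigl(-\lambda_kX^k_r-\xi^k_r+B^k(r,X_r)\bigr)\,dr+W^k_t-W^k_s .
\]
\end{enumerate}
The solution is \emph{strong} if $X$ is adapted to the normal filtration $(\cF^W_t)$ generated by $W$.
\end{definition}

\begin{remark}
Condition (ii) is automatic if $B$ is bounded, or bounded on compact sets. In (i), $\xi$ need not be integrable at time $0$; this leaves room for rough initial conditions. The definition in \cite{DFRV} asks only for integrability of $\langle\nabla V(X_t),h\rangle$, $h\in D(A)$. However, for the initial conditions in the uniqueness theorem of that paper, \cite[Theorem 2.12]{DFRV} gives $\int_0^T|\nabla V(X_t)|^2dt<\infty$. Those solutions are therefore solutions in our sense.
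\end{remark}

We can now state the main theorem.

\begin{theorem}\label{main}
Let $z\in H$ be arbitrary, and suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $B$ is bounded in some neighborhood of $(0,z)$ in $[0,T]\times H$;
\item[(b)] $V=0$.
\end{enumerate}
Then every solution of \eqref{SDE} is strong. Any two solutions starting from $z$, defined on the same filtered space and driven by the same $W$, are indistinguishable.
\end{theorem}

For existence, let $\partial^0V(x)$ be the element of least norm of $\partial V(x)$, and put $|\partial^0V(x)|=\infty$ if $\partial V(x)$ is empty.

\begin{theorem}\label{exist}
Suppose that $B$ is bounded and that
\begin{equation}\label{L1}
\int_H|\partial^0V|\,d\gamma<\infty .
\end{equation}
Then \eqref{SDE} has a pathwise unique strong solution for every $z\in H$. If $V$ is G\^ateaux differentiable $\gamma$-a.e., then $\xi_t=\nabla V(X_t)$, $dt\otimes P$-a.e.
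\end{theorem}

Da Prato, Flandoli, R\"ockner and Veretennikov \cite[Theorem 1.5]{DFRV} obtained pathwise uniqueness for bounded $B=B(x)$ and for $\gamma$-almost every $z$. They assume $V\in L^{2+\eps}(\gamma)$, $\nabla V\in L^2(\gamma;H)$ and a bound on $D^2V$. Theorem \ref{main} removes the exceptional set and all three assumptions. The exceptional set is present already for $V=0$, in the papers of Da Prato, Flandoli, Priola and R\"ockner on drifts that are bounded \cite{DFPR13} or bounded on balls \cite{DFPR15}. For general, nonlocal drifts, the earlier results for every $z$ that we know of require a modulus of continuity. We refer to Da Prato and Flandoli \cite{DF} and Anzeletti, Butkovsky, Gerencs\'er and Shaposhnikov \cite{ABGS} for H\"older drifts, and to Wang \cite{W16} and Lu, Yang and Li \cite{LYL} for Dini drifts.

Case (b) imposes nothing on $B$ beyond Definition \ref{def}(ii), and the exponent $2$ there cannot be lowered (Section \ref{finite}). Since $-\nabla V$ may be included in $B$, this case also covers all solutions along which $\nabla V$ is square integrable, whether or not $V$ is convex. We do not know whether the boundedness near $(0,z)$ in (a) can be dropped for general convex $V$.

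The proof, given in Section \ref{proof}, uses no Zvonkin transformation. It has the following ingredients.

First, we estimate the derivative of approximate solutions with respect to the noise, through the Kolmogorov equation for its matrix of second moments. In finite dimensions, energy estimates for such moment equations are due to Beck, Flandoli, Gubinelli and Maurelli \cite{BFGM}; see also Luo and Zhao \cite{LZ}. Here the constants must not depend on the dimension or on $D^2V$. We achieve this because the Hessian term in the Bochner identity, which also underlies the maximal regularity theorem of Da Prato and Lunardi \cite{DL}, is controlled by the dissipation in the matrix equation.

Second, we integrate against the law at time $s$ of the unperturbed process started at $z$, instead of the invariant measure. For the Ornstein--Uhlenbeck process this reference measure is used in \cite{LYL} to prove uniqueness in law. For general $V$ it creates a singularity at $s=0$, which we control by a Hardy inequality.

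Third, we cut off the unbounded part of the drift so that its square has a uniformly small potential. This adapts a classical reduction for additive functionals; compare \cite{AM}.

Fourth, we compare a given solution with the approximate ones by interpolating between their noises and applying Girsanov's theorem. This is modeled on \cite[Lemma 6.1]{DFRV}. It replaces the compactness argument by which Meyer-Brandis and Proske \cite{MP} and R\"ockner and Zhao \cite{RZ} pass from derivative bounds to strong solutions.

In finite dimensions, the theorem of Veretennikov \cite{V} for bounded drifts has been extended to subcritical and critical Lebesgue classes \cite{KR,RZ}, to Morrey classes \cite{K} and to form-bounded drifts \cite{KM,LZ}. Those works assume a bound on the drift in a function space. They also give existence, and in several cases regular flows, which Theorem \ref{main} does not address.

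The paper is arranged as follows. Section \ref{sec:ex} introduces the approximations and constructs solutions. Section \ref{sec:reg} contains the estimates for the Kolmogorov equation, and Section \ref{sec:new} rewrites the SDE in a form to which they apply. Theorem \ref{main} is proved in Sections \ref{proof} and \ref{sec:lem}. Section \ref{sec:app} gives applications.

We close with some notation. The span of $e_1,\dots,e_d$ is $H_d$, and $\pi_d$ is the orthogonal projection onto it; if $\dim H\le d$, then $H_d=H$. The closed ball with center $z$ and radius $r$ is $\Ball(z,r)$. The Hilbert--Schmidt norm of a matrix or tensor is $\|\cdot\|$, and $(Db)_{il}=\partial_lb_i$. The law of $W$ on the space of sequences $w=(w^k)$ of continuous paths is the Wiener measure $\Q$. For a probability measure $\mu$ we put $\Ent_\mu(f)=\int f\log f\,d\mu-\int f\,d\mu\,\log\int f\,d\mu$.

\section{Existence}\label{sec:ex}

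We begin with approximations of the equation with $B=0$. They are needed for uniqueness as well.

A function $U\in C^\infty(H_d)$ is called \emph{admissible} if $D^2U\ge\omega I$ and all its derivatives of order at least two are bounded. We call it \emph{quadratic} if $U(x)=-\frac12\langle Ax,x\rangle$. For $x\in H$ and a path $w$, let $Z^U(x,w)$ be the solution of
\[
Z_t=\pi_dx-\int_0^t\nabla U(Z_s)\,ds+\pi_dw_t .
\]
Under $\Q$ this is the diffusion with Kolmogorov operator
\[
\cL u=\tfrac12\Tr D^2u-\langle\nabla U,\nabla u\rangle .
\]
Its semigroup $P_t$ is symmetric with respect to the probability measure $\nu_U$ proportional to $e^{-2U}dx$. Since $U$ is convex, the following inequalities hold for $t>0$, $x,y\in H_d$, bounded Borel $f\ge0$ and Lipschitz $\varphi$:
\begin{gather}
(P_tf(x))^2\le P_t(f^2)(y)\,e^{|x-y|^2/t},\label{harnack}\\
\Var_{P_t(x,\cdot)}(\varphi)\le tP_t|\nabla\varphi|^2(x),\qquad
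\Ent_{P_t(x,\cdot)}(\varphi^2)\le2tP_t|\nabla\varphi|^2(x),\label{lsi}\\
\tfrac t2\,|\nabla P_tf(x)|^2\le P_tf(x)\,\Ent_{P_t(x,\cdot)}(f).\label{rlsi}
\end{gather}
These are Wang's Harnack inequality and the local Poincar\'e, logarithmic Sobolev and reverse logarithmic Sobolev inequalities; see \cite[Theorems 5.6.1, 4.7.2 and 5.5.2]{BGL}, where the generator is $2\cL$.

For $\alpha>0$ let $V_\alpha(x)=\inf_y\{V(y)+|x-y|^2/(2\alpha)\}$. We recall from \cite{Br} that $V_\alpha$ is convex, $\inf V\le V_\alpha\le V$, $\nabla V_\alpha$ is $\alpha^{-1}$-Lipschitz, and
\begin{equation}\label{yosida}
\nabla V_\alpha(x)\in\partial V\bigl(x-\alpha\nabla V_\alpha(x)\bigr),\qquad|\nabla V_\alpha(x)|\le|\partial^0V(x)|.
\end{equation}
Moreover, $\nabla V_\alpha(x)\to\partial^0V(x)$ as $\alpha\to0$ whenever $\partial V(x)\neq\emptyset$.

Put $O^k_t(w)=w^k_t-\lambda_k\int_0^te^{-\lambda_k(t-s)}w^k_s\,ds$. By (H1), $O(w)$ is a continuous path in $H$ for $\Q$-a.e.\ $w$; see \cite{IMMTZ} or \cite[Lemma 2.1]{LYL}. For such $w$ and every $x\in H$, let $Z^\alpha(x,w)$ be the unique continuous solution of
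\[
Z_t=e^{tA}x-\int_0^te^{(t-s)A}\nabla V_\alpha(Z_s)\,ds+O_t(w).
\]

\begin{lemma}\label{galerkin}
For each $\alpha>0$ there are admissible functions $U_{\alpha,d}$ on $H_d$ such that, for all $x$ and $w$ as above, $Z^{U_{\alpha,d}}(x,w)\to Z^\alpha(x,w)$ uniformly on $[0,T]$ as $d\to\infty$. If $V=0$, they are quadratic.
\end{lemma}

\begin{proof}
Let $\eta_d$ be a smooth probability density on $H_d$ supported in $\Ball(0,1/d)$, and set $U_{\alpha,d}(x)=-\frac12\langle Ax,x\rangle+(V_\alpha|_{H_d}*\eta_d)(x)$. This function is admissible. The difference $y=Z^{U_{\alpha,d}}-\pi_dZ^\alpha$ satisfies
\[
|y_t|\le\frac1\alpha\int_0^t\Bigl(|y_s|+|(I-\pi_d)Z^\alpha_s|+\frac1d\Bigr)\,ds .
\]
Since $Z^\alpha$ has compact range, $(I-\pi_d)Z^\alpha\to0$ uniformly. Gronwall's lemma concludes the proof.
\end{proof}

If $y\in C([s,t];H)$ and $g\in L^1(s,t;H)$ satisfy $dy^k=(-\lambda_ky^k+g^k)\,dr$ for all $k$, then
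\begin{equation}\label{energy}
|y_t|^2\le|y_s|^2+2\int_s^t\langle y_r,g_r\rangle\,dr .
\end{equation}
Indeed, this holds for $\pi_dy$ and $\pi_dg$, and we let $d\to\infty$. As $\nabla V_\alpha$ is monotone, it follows that $x\mapsto Z^\alpha_t(x,w)$ is $1$-Lipschitz.

\begin{proof}[Proof of Theorem \ref{exist}]
In view of Theorem \ref{main}, whose proof does not use the present one, we only have to construct a solution and identify $\xi$. By Girsanov's theorem we may assume $B=0$. We work under $\Q$.

By \eqref{L1}, $V<\infty$ $\gamma$-a.e., and $\nabla V_\alpha$ converges in $L^1(\gamma;H)$. Let $\nu$ and $\nu_\alpha$ be the probability measures proportional to $e^{-2V}\gamma$ and $e^{-2V_\alpha}\gamma$. Then $\nu$ charges every ball, and $C^{-1}\nu\le\nu_\alpha\le C\gamma$ with $C$ independent of $\alpha$. Passing to the limit in Lemma \ref{galerkin} gives two standard facts: $\nu_\alpha$ is invariant for $Z^\alpha$, and the semigroup $P^\alpha_t$ of $Z^\alpha$ satisfies \eqref{harnack} for $f\in C_b(H)$.

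By \eqref{energy} and the monotonicity of $\nabla V_{\alpha'}$,
\[
F_{\alpha,\alpha'}(x):=\E\sup_t|Z^\alpha_t(x)-Z^{\alpha'}_t(x)|\le2\,\E\int_0^T|\nabla V_\alpha-\nabla V_{\alpha'}|(Z^\alpha_t(x))\,dt .
\]
Hence $\int F_{\alpha,\alpha'}\,d\nu\le2C^2T\int|\nabla V_\alpha-\nabla V_{\alpha'}|\,d\gamma\to0$ as $\alpha,\alpha'\to0$. The functions $F_{\alpha,\alpha'}$ are $2$-Lipschitz, so they tend to $0$ at every point. Thus $Z^\alpha=Z^\alpha(z)$ converges uniformly in time, in probability, to a continuous adapted process $Z$.

Fix $s>0$. Divide \eqref{harnack} by the exponential and integrate in $y$ against $\nu_\alpha\ge C^{-1}\nu$. This gives
\begin{equation}\label{L2bound}
(P^\alpha_sf(z))^2\le C_s\int f^2\,d\nu_\alpha,\qquad f\in C_b(H),
\end{equation}
with $C_s$ independent of $\alpha$. For continuous $g\ge0$, take $f(x)=\E[1\wedge\int_0^{T-s}g(Z^\alpha_t(x))\,dt]$. Since $f^2\le f$, the Markov property yields
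\begin{equation}\label{occupation}
\Bigl(\E\Bigl[1\wedge\int_s^Tg(Z^\alpha_t)\,dt\Bigr]\Bigr)^2\le C_sCT\int g\,d\gamma .
\end{equation}
The processes $\xi^\alpha=\nabla V_\alpha(Z^\alpha)$ satisfy, for every $\delta>0$,
\[
|\xi^\alpha-\xi^{\alpha'}|\le|\nabla V_\alpha-\nabla V_\delta|(Z^\alpha)+\delta^{-1}|Z^\alpha-Z^{\alpha'}|+|\nabla V_\delta-\nabla V_{\alpha'}|(Z^{\alpha'}).
\]
Let $\alpha,\alpha'\to0$ and then $\delta\to0$. By \eqref{occupation}, $\xi^\alpha$ converges in $L^1(s,T;H)$ in probability, for every $s>0$. The limit $\xi$ satisfies $\xi_t\in\partial V(Z_t)$ a.e., by \eqref{yosida} and the closedness of the graph of $\partial V$. So $(Z,\xi)$ is a solution.

Finally, \eqref{L2bound} gives $(\E f(Z_s))^2\le C_sC\int f^2d\gamma$ for $f\in C_b(H)$. The law of $Z_s$ is therefore absolutely continuous with respect to $\gamma$. This proves the last assertion, because $\partial V=\{\nabla V\}$ at points of G\^ateaux differentiability.
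\end{proof}

\section{Regularity theory for the approximating Kolmogorov operators}\label{sec:reg}

In this section $U$ is admissible on $H_d$, $z\in H_d$ and $\nu=\nu_U$. For $s>0$ we write $\mu_s=P_s(z,\cdot)=\rho_s\nu$; the density $\rho_s$ is smooth and positive. The norm of $L^2(\mu_s)$ is denoted by $\|\cdot\|_s$.

\subsection{Uniform estimates on the transition probabilities}

\begin{lemma}[Hardy inequality]\label{hardy}
Suppose that $\nu(\Ball(z,r))\ge e^{-\Lambda}$, and put
\begin{equation}\label{kappa}
\kappa(s)=\frac{3r}{s}+2\sqrt{\frac\Lambda s}.
\end{equation}
Then every bounded Lipschitz function $\varphi$ satisfies
\[
\|\varphi\,\nabla\log\rho_s\|_s\le4\|\nabla\varphi\|_s+\kappa(s)\|\varphi\|_s .
\]
\end{lemma}

\begin{proof}
Let $t=s/2$ and $\ell=2r^2/s+\Lambda$. Integrating \eqref{harnack} over $y\in\Ball(z,r)$ gives $(\int f\rho_t\,d\nu)^2\le e^\ell\int f^2d\nu$. Hence $\|\rho_t\|_{L^2(\nu)}\le e^{\ell/2}$.

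For bounded $f>0$, \eqref{rlsi} and Jensen's inequality give
\[
\frac t2|\nabla\log P_tf|^2\le\frac{P_t(f\log f)}{P_tf}-\log P_tf\le\log\frac{P_t(f^2)}{(P_tf)^2},
\]
that is,
\[
P_tf\,\exp\Bigl(\frac t4|\nabla\log P_tf|^2\Bigr)\le\bigl(P_t(f^2)\bigr)^{1/2}.
\]
Since $P_t$ and $\nabla P_t$ are bounded on $L^2(\nu)$, truncation extends this inequality, $\nu$-a.e., to $f=\rho_t$. By symmetry $P_t\rho_t=\rho_s$. Integrating against $\nu$, we obtain
\[
\int\exp\Bigl(\frac s8|\nabla\log\rho_s|^2\Bigr)\,d\mu_s\le\|\rho_t\|_{L^2(\nu)}\le e^{\ell/2}.
\]
Now apply the entropy inequality $\int\varphi^2\psi\,d\mu_s\le\Ent_{\mu_s}(\varphi^2)+\|\varphi\|_s^2\log\int e^\psi d\mu_s$, followed by \eqref{lsi}:
\[
\frac s8\|\varphi\,\nabla\log\rho_s\|_s^2\le2s\|\nabla\varphi\|_s^2+\frac\ell2\|\varphi\|_s^2 .
\]
The claim follows because $2\sqrt{\ell/s}\le\kappa(s)$.
\end{proof}

For a vector field $v\in C_b^\infty(H_d;H_d)$ define
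\[
\dv_sv=\dv v+\langle\nabla\log\rho_s-2\nabla U,v\rangle,\qquad
\cE_s(v)=\int\bigl(\|Dv\|^2+2\langle D^2U\,v,v\rangle\bigr)\,d\mu_s .
\]

\begin{proposition}\label{div}
Let $\kappa$ be as in Lemma \ref{hardy}, or let $U$ be quadratic and $\kappa(s)=s^{-1/2}$. Then
\begin{equation}\label{divineq}
\|\dv_sv\|_s\le5\,\cE_s(v)^{1/2}+\kappa(s)\|v\|_s .
\end{equation}
Moreover, $\int\langle v,\nabla\varphi\rangle\,d\mu_s=-\int\varphi\,\dv_sv\,d\mu_s$ for $\varphi\in C^1_b(H_d)$.
\end{proposition}

\begin{proof}
By a cutoff we may assume that $v$ has compact support; the second assertion is then clear. For smooth $\Psi$, two integrations by parts give the Bochner identity
\begin{equation}\label{bochner}
\int\bigl(\dv v-\langle\nabla\Psi,v\rangle\bigr)^2e^{-\Psi}dx=\int\bigl(\Tr(Dv\,Dv)+\langle D^2\Psi\,v,v\rangle\bigr)e^{-\Psi}dx .
\end{equation}
Note that $\Tr(Dv\,Dv)\le\|Dv\|^2$.

If $U$ is quadratic, then $\mu_s=e^{-\Psi}dx$ is Gaussian, and $D^2\Psi$ is diagonal with entries
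\[
\frac{2\lambda_k}{1-e^{-2\lambda_ks}}\le2\lambda_k+\frac1s .
\]
Hence $\|\dv_sv\|_s^2\le\cE_s(v)+s^{-1}\|v\|_s^2$.

In the general case put $\tilde v=\sqrt{\rho_s}\,v$. Then
\[
\sqrt{\rho_s}\,\dv_sv=\bigl(\dv\tilde v-2\langle\nabla U,\tilde v\rangle\bigr)+\tfrac12\langle\nabla\log\rho_s,\tilde v\rangle .
\]
Applying \eqref{bochner} to $\tilde v$ with $\Psi=2U$, we find that the first term has norm at most $\cE_s(v)^{1/2}+\frac12\||v|\nabla\log\rho_s\|_s$ in $L^2(\nu)$. Therefore
\[
\|\dv_sv\|_s\le\cE_s(v)^{1/2}+\bigl\||v|\,\nabla\log\rho_s\bigr\|_s .
\]
Lemma \ref{hardy} with $\varphi=|v|$ gives \eqref{divineq}.
\end{proof}

\subsection{Estimates on the derivative with respect to the noise}\label{sec:der}

A function or vector field on $[0,T]\times H_d$ is called \emph{regular} if it and each of its spatial derivatives are bounded and jointly continuous. Put $\eps_0=10^{-5}$. Let $b=b_1+b_2$, where $b_1,b_2$ are regular vector fields such that, for some $\beta\ge1$ and $\tau\in[0,T]$,
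\begin{gather}
|b_1|\le\beta,\qquad b_2(s,\cdot)=0\quad\text{for }s<\tau,\label{split}\\
h(s,x):=\int_s^TP_{t-s}\bigl(|b_2(t,\cdot)|^2\bigr)(x)\,dt\le\eps_0\quad\text{for all }s,x.\label{kato}
\end{gather}
Let $Y(w)$ be the solution of
\begin{equation}\label{Y}
Y_t=z+\int_0^t\bigl(b(s,Y_s)-\nabla U(Y_s)\bigr)\,ds+\pi_dw_t .
\end{equation}
Put $K=Db-D^2U$, and let $J_{s,t}$ solve $\partial_tJ_{s,t}=K(t,Y_t)J_{s,t}$ with $J_{s,s}=I$. For $f\in C_b^\infty(H_d)$ with $|\nabla f|\le1$, define
\begin{equation}\label{G}
G(w)=f(Y_T(w)),\qquad\cD_sG=J_{s,T}^*\nabla f(Y_T).
\end{equation}
Equation \eqref{Y} is solved path by path. By variation of constants, for every $w$ and every $u\in L^2(0,T;H)$,
\begin{equation}\label{chain}
G\Bigl(w+\int_0^\cdot u\Bigr)-G(w)=\int_0^1\!\!\int_0^T\Bigl\langle\cD_sG\Bigl(w+a\int_0^\cdot u\Bigr),u_s\Bigr\rangle\,ds\,da .
\end{equation}
The next estimate is the core of the paper.

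\begin{theorem}\label{key}
Assume \eqref{split} and \eqref{kato}, and let $\kappa$ be as in Proposition \ref{div}. Then, for $0<s\le T$,
\[
\E_\Q|\cD_sG|^2\le2\exp\Bigl(1253\,\beta^2T+2\beta\int_s^T\kappa(t)\,dt+\frac12\int_{s\vee\tau}^T\kappa(t)^2\,dt\Bigr).
\]
\end{theorem}

\begin{proof}
\emph{Step} 1 (The matrix equation). Write $\cA=\partial_s+\cL$. Let
\[
M(s,x)=\E_{s,x}\bigl[J_{s,T}^*\nabla f(Y_T)\otimes J_{s,T}^*\nabla f(Y_T)\bigr],
\]
where $Y$ is started from $x$ at time $s$. This matrix is symmetric and nonnegative. The noise is additive, so the spatial derivatives of the flow are bounded by deterministic constants, and $M$ is regular. The Markov property gives $M(s,x)=\E_{s,x}[J_{s,t}^*M(t,Y_t)J_{s,t}]$. Hence $M$ solves the backward equation
\begin{equation}\label{Meq}
\cA M+\sum_ib_i\,\partial_iM+K^*M+MK=0 ,
\end{equation}
where, here and in Step 3, the summation index $i$ labels the coordinates of $b$. Set
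\[
m=\Tr M,\qquad N=M+mI,\qquad\theta^2=\|M\|^2+m^2,
\]
\[
\Gamma^2=\|DM\|^2+|\nabla m|^2+4\Tr(M\,D^2U\,M).
\]
Since $\|M\|\le m$, we have
\begin{equation}\label{elem}
\|M\|\le\theta/\sqrt2,\qquad|Nb|\le\sqrt2\,\theta|b|,\qquad|\nabla\theta^2|\le2\theta\Gamma .
\end{equation}
From \eqref{Meq} and the rule $\cA(u^2)=2u\cA u+|\nabla u|^2$,
\[
\cA\theta^2=\|DM\|^2+|\nabla m|^2-\langle b,\nabla\theta^2\rangle-4\Tr(MNK).
\]
As $m\Tr(M\,D^2U)\ge0$, this implies
\begin{equation}\label{theta}
\cA\theta^2\ge\Gamma^2-2\theta\Gamma|b|-4\Tr(MN\,Db).
\end{equation}

\emph{Step} 2 (A weight). The function $h$ is regular and $\cA h=-|b_2|^2$. Let $g=(1+h/\eps_0)^{-1/7}$. By \eqref{kato}, $2^{-1/7}\le g\le1$ and
\[
\cA g^2=\frac{2g^2|b_2|^2}{7(\eps_0+h)}+9|\nabla g|^2\ge\frac{g^2|b_2|^2}{7\eps_0}+9|\nabla g|^2 .
\]
Furthermore, $|\langle\nabla g^2,\nabla\theta^2\rangle|\le4g\Gamma\,\theta|\nabla g|\le\frac12g^2\Gamma^2+8\theta^2|\nabla g|^2$. Together with \eqref{theta}, this gives
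\begin{equation}\label{pointwise}
\cA(g^2\theta^2)\ge\tfrac12g^2\Gamma^2+\theta^2|\nabla g|^2+\frac{g^2\theta^2|b_2|^2}{7\eps_0}-2g^2\theta\Gamma|b|-4g^2\Tr(MN\,Db).
\end{equation}
We introduce three functions of $s$:
\[
y=\|g\theta\|_s,\qquad a=\bigl(\|g\Gamma\|_s^2+\|\theta\nabla g\|_s^2\bigr)^{1/2},\qquad j=\|g\theta b_2\|_s .
\]
Note that $\|g\theta b\|_s\le\beta y+j$.

\emph{Step} 3 (Integration by parts). Let $v_k=gMe_k$ and $\varphi_k=g\langle Nb,e_k\rangle$. Then
\begin{equation}\label{ibp}
g^2\Tr(MN\,Db)=\sum_k\langle v_k,\nabla\varphi_k\rangle-g^2\sum_{i,k,l}M_{lk}(\partial_lN_{ki})b_i-g\langle\nabla g,MNb\rangle .
\end{equation}
By the Cauchy--Schwarz inequality and \eqref{elem}, the triple sum is at most
\[
\|M\|\bigl(\|DM\|+|\nabla m|\bigr)|b|\le\theta\Gamma|b|
\]
in absolute value, and $|MNb|\le\theta^2|b|$. The last two terms of \eqref{ibp} therefore contribute at most $2a\|g\theta b\|_s$ to the integral against $\mu_s$. For the first term we have
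\[
\sum_k\cE_s(v_k)\le2a^2,\qquad\sum_k\|v_k\|_s^2\le\frac{y^2}2,\qquad\sum_k\|\varphi_k\|_s^2\le2\|g\theta b\|_s^2 .
\]
By Proposition \ref{div}, its integral is at most $(10a+\kappa y)\|g\theta b\|_s$ in absolute value. Altogether,
\begin{equation}\label{trace}
\Bigl|\int g^2\Tr(MN\,Db)\,d\mu_s\Bigr|\le(12a+\kappa y)(\beta y+j).
\end{equation}

\emph{Step} 4 (Conclusion). It\^o's formula for $Z=Z^U(z,\cdot)$ gives $(y^2)'=\int\cA(g^2\theta^2)\,d\mu_s$. By \eqref{pointwise} and \eqref{trace},
\[
(y^2)'\ge\frac{a^2}2+\frac{j^2}{7\eps_0}-(50a+4\kappa y)(\beta y+j).
\]
Since $j=0$ for $s<\tau$, Young's inequality gives
\[
50a(\beta y+j)\le\frac{a^2}2+2500(\beta^2y^2+j^2),\qquad4\kappa yj\le\kappa^2y^21_{\{s\ge\tau\}}+4j^2 .
\]
As $1/(7\eps_0)>2504$, we arrive at
\[
(y^2)'\ge-\bigl(2500\beta^2+4\beta\kappa+\kappa^21_{\{s\ge\tau\}}\bigr)y^2 .
\]
Now $y(T)\le\sqrt2$ and $\|m(s,\cdot)\|_s\le2^{1/7}y(s)$, so
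\begin{equation}\label{mbound}
\|m(s,\cdot)\|_s\le2^{9/14}\exp\Bigl(1250\beta^2T+2\beta\int_s^T\kappa+\frac12\int_{s\vee\tau}^T\kappa^2\Bigr).
\end{equation}
Let $R$ be the stochastic exponential of $\int_0^\cdot\langle b(t,Z_t),dw_t\rangle$ at time $T$. By the Markov property and Girsanov's theorem,
\[
\E_\Q|\cD_sG|^2=\E_\Q\,m(s,Y_s)=\E_\Q[R\,m(s,Z_s)]\le\|R\|_{L^2(\Q)}\|m(s,\cdot)\|_s .
\]
By \eqref{kato} and the Markov property, the $n$th moment of $\int_0^T|b_2(t,Z_t)|^2dt$ is at most $n!\,\eps_0^n$ (Khasminskii's argument). Comparing $R^2$ with the stochastic exponential for $4b$ by the Cauchy--Schwarz inequality, we get
\[
\|R\|_{L^2(\Q)}^4\le\E_\Q\exp\Bigl(6\int_0^T|b(t,Z_t)|^2dt\Bigr)\le\frac{e^{12\beta^2T}}{1-12\eps_0}.
\]
With \eqref{mbound}, this proves the theorem.
\end{proof}

\begin{corollary}\label{uniform}
Assume \eqref{split} and \eqref{kato}. Suppose that either
\begin{enumerate}
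\item[(a)] $\tau>0$ and $\nu\bigl(\Ball(z,\frac1{12\beta})\bigr)\ge e^{-\Lambda}$, or
\item[(b)] $U$ is quadratic.
\end{enumerate}
Then $\E_\Q\int_0^T|\cD_sG|^2ds\le C$, where $C$ depends only on $\beta,T,\tau,\Lambda$ in case \textup{(a)}, and only on $\beta,T$ in case \textup{(b)}.
\end{corollary}

\begin{proof}
In case (a) use \eqref{kappa} with $r=1/(12\beta)$. Then
\[
2\beta\int_s^T\kappa\le\tfrac12\log(T/s)+8\beta\sqrt{\Lambda T},\qquad\int_\tau^T\kappa^2\le T\kappa(\tau)^2 .
\]
In case (b), $2\beta\int_s^T\kappa\le4\beta\sqrt T$ and $\int_s^T\kappa^2=\log(T/s)$. In both cases $\E_\Q|\cD_sG|^2$ is bounded by a constant times $s^{-1/2}$.
\end{proof}

\section{Reformulation of the SDE}\label{sec:new}

We shall move the drift $B$ into the noise. The following standard facts describe the result.

\begin{lemma}\label{girsanov}
Let $u$ be progressively measurable with $\int_0^T|u_t|^2dt<\infty$ a.s., and let $\tW=W+\int_0^\cdot u_t\,dt$.
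\begin{enumerate}
\item[(i)] If $\int_0^T|u_t|^2dt\le c$ for a constant $c$, then $(\E\,\Phi(\tW))^2\le e^c\,\E_\Q\Phi^2$ for all Borel $\Phi\ge0$.
\item[(ii)] The law of $\tW$ is absolutely continuous with respect to $\Q$, and
\[
\Delta(t):=\sup\bigl\{|P(\tW\in S)-\Q(S)|:S\in\sigma(w_s,\,s\le t)\bigr\}\to0\qquad\text{as }t\to0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $R$ be the stochastic exponential of $-\int_0^\cdot\langle u,dW\rangle$ at time $T$. Under $R\cdot P$ the process $\tW$ has law $\Q$, and $\E R^{-1}\le e^c$. Now use the Cauchy--Schwarz inequality.

(ii) Replace $u$ by $0$ from the time at which $\int_0^t|u|^2$ reaches $c$, apply (i), and let $c\to\infty$. This gives absolute continuity. As $t\to0$, the conditional expectations of the density given $\sigma(w_s,\,s\le t)$ tend to $1$ in $L^1(\Q)$, by backward martingale convergence and Blumenthal's zero--one law.
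\end{proof}

From now on we put
\begin{equation}\label{tW}
\tW_t=W_t+\int_0^tB(s,X_s)\,ds .
\end{equation}
The next result needs only (H1)--(H4); in particular, \eqref{L1} is not assumed.

\begin{proposition}\label{approx}
Let $X$ be a solution of \eqref{SDE}. There are $d_n\to\infty$ and admissible functions $U_n$ on $H_{d_n}$, quadratic if $V=0$, such that
\begin{equation}\label{conv}
Z^{U_n}_t(z,\tW)\to X_t\quad\text{in probability, for every }t\in[0,T].
\end{equation}
\end{proposition}

\begin{proof}
By Lemma \ref{girsanov}(ii), $Z^\alpha=Z^\alpha(z,\tW)$ is well defined. By Lemma \ref{galerkin} it suffices to show that $Z^\alpha_t\to X_t$ in probability for each $t>0$.

\emph{Step} 1 (Positive times). Let $0<s<t$, and let $Y$ be a continuous path in $H$ which solves $dY=(AY-\nabla V_\alpha(Y))\,dr+d\tW$ coordinatewise on $[s,t]$. Put $y=X-Y$ and $p=\nabla V_\alpha(Y)$. By \eqref{yosida} and the monotonicity of $\partial V$ and of $\nabla V_\alpha$, respectively,
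\[
\langle y,p-\xi\rangle\le\alpha\langle p,\xi-p\rangle\le\frac\alpha4|\xi|^2,\qquad
\langle y,p-\xi\rangle\le\langle y,\nabla V_\alpha(X)-\xi\rangle\le2|\xi||y| .
\]
In \eqref{energy} use the first bound where $|\xi|\le\alpha^{-1/4}$, and the second elsewhere. With $I_\alpha=\int_s^T|\xi_r|1_{\{|\xi_r|>\alpha^{-1/4}\}}dr$, we get
\[
\sup_{[s,t]}|y|^2\le|y_s|^2+T\sqrt\alpha+4I_\alpha\sup_{[s,t]}|y| .
\]
Hence
\begin{equation}\label{stab}
|X_t-Y_t|\le|X_s-Y_s|+c_\alpha(s),
\end{equation}
where $c_\alpha(s)=\alpha^{1/4}\sqrt T+4I_\alpha\to0$ a.s.\ as $\alpha\to0$.

\emph{Step} 2 (Small times). Let $0<s\le T/2$ and $\tW'=\tW_{s+\cdot}-\tW_s$. Apply \eqref{stab} on $[s,2s]$ to the path $Y_{s+r}=Z^\alpha_r(z,\tW')$. This gives
\[
|Z^\alpha_s(z,\tW')-z|\le|X_s-z|+|X_{2s}-z|+c_\alpha(s).
\]
On $[0,s]$, the laws of $\tW$ and $\tW'$ are both within $\Delta(2s)$ of the Wiener measure. Therefore, for every $r>0$,
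\[
\limsup_{\alpha\to0}P(|Z^\alpha_s-z|>r)\le2\Delta(2s)+P\bigl(|X_s-z|+|X_{2s}-z|\ge r\bigr),
\]
and the right-hand side tends to $0$ with $s$. Finally, \eqref{stab} for $Y=Z^\alpha$ gives
\[
|X_t-Z^\alpha_t|\le|X_s-z|+|Z^\alpha_s-z|+c_\alpha(s).
\]
Let $\alpha\to0$ and then $s\to0$.
\end{proof}

Now let $U$ be admissible, let $b$ be a regular vector field, and put $Z=Z^U(z,\tW)$. Then $Z$ solves \eqref{Y}, with initial point $\pi_dz$, for the path $w=W+\int_0^\cdot u$, where $u_t=B(t,X_t)-b(t,Z_t)$. With $G$ as in \eqref{G}, this means that
\begin{equation}\label{identity}
f(Z_T)=G\Bigl(W+\int_0^\cdot u_t\,dt\Bigr).
\end{equation}
We shall choose $U$ and $b$ so that $u$ is small while the derivative of $G$ stays bounded.

\section{Proof of Theorem \ref{main}}\label{proof}

The function $V$ enters only through \eqref{conv}. We isolate this fact for use in Section \ref{reflected}. The proof relies on three lemmas which are established in Section \ref{sec:lem}.

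\begin{proposition}\label{criterion}
Let $W$ be as in \textup{(H4)}. Let $X$ be a continuous adapted process with $X_0=z$ and $\int_0^T|B(t,X_t)|^2dt<\infty$ a.s., and define $\tW$ by \eqref{tW}. Suppose that \eqref{conv} holds for some admissible $U_n$ on $H_{d_n}$ with $d_n\to\infty$. Suppose also that either \textup{(a)} $B$ is bounded near $(0,z)$, or \textup{(b)} all $U_n$ are quadratic. Then $X$ is adapted to $(\cF^W_t)$.
\end{proposition}

\begin{proof}
The hypotheses persist when $T$ is decreased. So it suffices to prove that $f(X_T)$ is $\cF^W_T$-measurable, where $f(x)=\arctan x^k$ and $k$ is arbitrary. Write $Z^n=Z^{U_n}(z,\tW)$ and fix $\eps>0$.

\emph{Step} 1 (Splitting the drift). By Lemma \ref{girsanov}(ii) there is $\delta\in(0,\frac14)$ such that
\begin{equation}\label{ac}
\Q(S)\le4\delta\quad\Longrightarrow\quad P(\tW\in S)\le\eps .
\end{equation}
For $\beta\ge1$ and $\tau\in[0,T)$ let
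\[
B_1=B\,1_{\{|B|\le\beta\}},\qquad B_2=B\,1_{\{|B|>\beta\}}1_{\{t\ge\tau\}},
\]
and let $\Omega_0$ be the event on which
\[
B(t,X_t)=(B_1+B_2)(t,X_t)\ \text{ for all }t,\qquad\int_0^T|B_2(t,X_t)|^2dt\le\frac{\delta\eps_0}2 .
\]
We fix $\tau$ and $\beta$ so that $P(\Omega_0)\ge1-\eps$. In case (b) take $\tau=0$ and $\beta$ large, using dominated convergence. In case (a), first take $\tau>0$ so small that, with probability at least $1-\eps/2$, the path $(t,X_t)_{t\le\tau}$ stays in a neighborhood on which $B$ is bounded. Then take $\beta$ large.

\emph{Step} 2 (Smoothing). Let $P'$ be the probability measure whose density with respect to $P$ is proportional to $(1+\int_0^T|B(t,X_t)|^2dt)^{-1}$. Let $\sigma(dt,dx)=dt\,P'(X_t\in dx)$. Then $B_1,B_2\in L^2(\sigma;H)$. The fields $\psi(t,\pi_lx)$ with $l\ge1$ and $\psi\in C_c^\infty([0,T]\times H_l;H_l)$ are dense in this space. Indeed, one first projects onto $H_l$ and conditions on $(t,\pi_lx)$, and then approximates in finite dimensions. In doing so, one can preserve the bound $\beta$ for $B_1$, and the vanishing on $\{t<\tau\}$ for $B_2$.

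For each fixed $\psi$, \eqref{conv} implies $\psi(t,\pi_lZ^n_t)\to\psi(t,\pi_lX_t)$ in $L^2(dt\otimes P';H)$. After passing to a subsequence, we therefore obtain regular vector fields $b^n_1,c^n$ on $[0,T]\times H_{d_n}$ such that $|b^n_1|\le\beta$, $c^n=0$ for $t<\tau$, and
\begin{equation}\label{smooth}
\int_0^T\Bigl(|b^n_1(t,Z^n_t)-B_1(t,X_t)|^2+|c^n(t,Z^n_t)-B_2(t,X_t)|^2\Bigr)dt\to0
\end{equation}
in probability.

\emph{Step} 3 (Cutting off). Apply Lemma \ref{cutoff} to $U_n$, $\pi_{d_n}z$, $c^n$ and $\delta$. It gives a regular function $\chi_n$ such that $b^n_2=\chi_nc^n$ satisfies \eqref{kato}. Put
\[
b^n=b^n_1+b^n_2,\qquad u^n_t=B(t,X_t)-b^n(t,Z^n_t).
\]
Since $\frac12<\log2$, \eqref{smooth} shows that $\int_0^T|c^n(t,Z^n_t)|^2dt\le\delta\eps_0\log2$ on $\Omega_0$, outside an event whose probability tends to $0$. By Lemma \ref{cutoff} and \eqref{ac}, after removing a further event of probability at most $\eps$, we also have $\chi_n(t,Z^n_t)=1$ for all $t$. Using \eqref{smooth} again, we conclude that
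\begin{equation}\label{small}
\limsup_{n\to\infty}P\Bigl(\int_0^T|u^n_t|^2dt>\eta^2\Bigr)\le2\eps\qquad\text{for every }\eta>0 .
\end{equation}

\emph{Step} 4 (The uniform bound). Let $G_n$ be defined by \eqref{G} with the data $U_n$, $b^n$, $\pi_{d_n}z$ and $f$. We claim that there is $C<\infty$ such that, for all large $n$,
\begin{equation}\label{bound}
\E_\Q\int_0^T|\cD_sG_n|^2ds\le C .
\end{equation}
In case (b) this is Corollary \ref{uniform}(b). In case (a) let $r=1/(12\beta)$, and choose $t>0$ with $\Delta(t)+P(|X_t-z|\ge r)<\frac12$. By \eqref{conv},
\[
\Q\bigl(|Z^{U_n}_t(z,\cdot)-\pi_{d_n}z|\le r\bigr)\ge P(|Z^n_t-z|<r)-\Delta(t)\ge\tfrac12
\]
for large $n$. Lemma \ref{ball} then bounds $\nu_{U_n}(\Ball(\pi_{d_n}z,r))$ from below, uniformly in $n$. So Corollary \ref{uniform}(a) gives \eqref{bound}.

\emph{Step} 5 (Conclusion). By \eqref{identity}, $f(Z^n_T)=G_n(W+\int_0^\cdot u^n)$. Combining \eqref{conv}, \eqref{small}, \eqref{bound} and Lemma \ref{shift}, we obtain for $0<\eta\le1$
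\[
\limsup_{n\to\infty}\E\bigl[1\wedge|f(X_T)-G_n(W)|\bigr]\le2\eps+\eta\sqrt{eC}.
\]
The constant $C$ depends on $\eps$ but not on $\eta$, so the left-hand side is at most $2\eps$. Since $\eps$ is arbitrary, $f(X_T)$ is a limit in probability of $\cF^W_T$-measurable random variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{approx} and \ref{criterion}, every solution is strong. Pathwise uniqueness follows by a standard device. Let $X^0,X^1$ be two solutions on the same filtered space, with the same $z$ and $W$. Enlarge the space by an independent fair coin $\zeta\in\{0,1\}$, and include $\zeta$ in $\cF_0$. Then $X^\zeta$ is again a solution, hence strong. For $i=0,1$ the event $\{X^\zeta_t\ne X^i_t\}$ belongs to $\cF^W_t$, so it is independent of $\zeta$. It is also disjoint from $\{\zeta=i\}$, so it has probability $0$. Thus $X^0_t=X^1_t$ a.s.\ for every $t$. By continuity, the two processes are indistinguishable.
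\end{proof}

\section{Main lemmata}\label{sec:lem}

In this section $U$ is admissible on $H_d$, $z\in H_d$, $\nu=\nu_U$, and $Z=Z^U(z,\cdot)$.

\begin{lemma}\label{cutoff}
Let $c$ be a regular vector field and $\delta\in(0,\frac14)$. There is a regular function $\chi$ with values in $[0,1]$ such that $b_2=\chi c$ satisfies \eqref{kato} and
\[
\Q\Bigl(\int_0^T|c(t,Z_t)|^2dt\le\delta\eps_0\log2\ \text{ and }\ \chi(t,Z_t)\ne1\text{ for some }t\Bigr)\le4\delta .
\]
\end{lemma}

\begin{proof}
Let $q=1/(\delta\eps_0)$ and
\[
\phi(s,x)=\E_\Q\exp\Bigl(-q\int_s^T\bigl|c\bigl(t,Z^U_{t-s}(x,\cdot)\bigr)\bigr|^2dt\Bigr).
\]
This function is regular. By the Feynman--Kac formula, $(\partial_s+\cL)\phi=q|c|^2\phi$ and $\phi(T,\cdot)=1$. Hence
\[
\int_s^TP_{t-s}\bigl((|c|^2\phi)(t,\cdot)\bigr)(x)\,dt=\frac{1-\phi(s,x)}q\le\delta\eps_0 .
\]
Take a smooth $\vartheta\colon\R\to[0,1]$ which vanishes on $(-\infty,\delta]$ and equals $1$ on $[2\delta,\infty)$. Set $\chi=\vartheta(\phi)$. Then $\chi^2\le\phi/\delta$, and \eqref{kato} follows.

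The process $L_t=\phi(t,Z_t)\exp(-q\int_0^t|c(s,Z_s)|^2ds)$ is a bounded martingale. Let $\varsigma$ be the first time at which $\phi(t,Z_t)\le2\delta$. On the event in the statement, $\varsigma\le T$ and $L_T\ge\frac12$. Its probability is therefore at most
\[
2\,\E_\Q[L_T1_{\{\varsigma\le T\}}]=2\,\E_\Q[L_\varsigma1_{\{\varsigma\le T\}}]\le4\delta .\qedhere
\]
\end{proof}

\begin{lemma}\label{ball}
If $P_t(z,\Ball(z,r))\ge\frac12$ for some $t,r>0$, then
\[
\nu(\Ball(z,r))\ge\frac18e^{-4R^2/t},\qquad\text{where }R=\frac{r+\sqrt{2t}}{1-e^{-\omega t}} .
\]
\end{lemma}

\begin{proof}
Let $\varphi(x)=|x-z|$. By \eqref{lsi}, its variance under $P_t(z,\cdot)$ is at most $t$. Chebyshev's inequality and the hypothesis give $P_t\varphi(z)\le r+\sqrt{2t}$. Since $D^2U\ge\omega I$, the function $P_t\varphi$ is $e^{-\omega t}$-Lipschitz. Therefore
\[
\int\varphi\,d\nu=\int P_t\varphi\,d\nu\le r+\sqrt{2t}+e^{-\omega t}\int\varphi\,d\nu .
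\]
The integral is finite, so it is at most $R$. Hence $\nu(\Ball(z,2R))\ge\frac12$. By \eqref{harnack}, $P_t(y,\Ball(z,r))\ge\frac14e^{-4R^2/t}$ for all $y\in\Ball(z,2R)$. Integrate against $\nu(dy)$ and use invariance.
\end{proof}

\begin{lemma}\label{shift}
Let $G$ be as in \eqref{G}, with $\E_\Q\int_0^T|\cD_sG|^2ds\le C$. Let $W$ and $u$ be as in Lemma \ref{girsanov}, and let $0<\eta\le1$. Then
\[
\E\Bigl[\Bigl|G\Bigl(W+\int_0^\cdot u\Bigr)-G(W)\Bigr|\,1_{\{\int_0^T|u_t|^2dt\le\eta^2\}}\Bigr]\le\eta\sqrt{eC}.
\]
\end{lemma}

\begin{proof}
Replace $u$ by $0$ from the time at which $\int_0^t|u|^2$ reaches $\eta^2$. This does not change $\int_0^\cdot u$ on the event considered, so we may assume that $\int_0^T|u|^2\le\eta^2$ always. Let $\Phi=(\int_0^T|\cD_sG|^2ds)^{1/2}$. By \eqref{chain} and Lemma \ref{girsanov}(i),
\[
\E\Bigl|G\Bigl(W+\int_0^\cdot u\Bigr)-G(W)\Bigr|\le\eta\int_0^1\E\,\Phi\Bigl(W+a\int_0^\cdot u\Bigr)\,da\le\eta\sqrt{eC}.\qedhere
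\]
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Reaction--diffusion equations}

Let $H=L^2(0,1)$ and let $A$ be the Laplacian with Dirichlet boundary conditions, so that (H1) holds. Let $\Psi\colon\R\to[0,\infty)$ be convex, and put
\[
V(x)=\int_0^1\Psi(x(\sigma))\,d\sigma .
\]
Then (H2) holds by Fatou's lemma. For every bounded Borel $B$, local or not, Theorem \ref{main} gives pathwise uniqueness from every $z\in L^2(0,1)$.

Suppose in addition that the right derivative of $\Psi$ satisfies $|\Psi'_+(a)|\le Ce^{C|a|}$. For continuous $x$ we have $\Psi'_+\circ x\in\partial V(x)$, so $|\partial^0V(x)|\le Ce^{C\|x\|_\infty}$. Since $\gamma$ is the law of a multiple of the Brownian bridge, \eqref{L1} holds. By Theorem \ref{exist}, there is a unique strong solution for every $z\in L^2(0,1)$, even when $V(z)=\infty$. This covers the potentials $\Psi(a)=|a|^{m+1}$, $m\ge1$, of \cite[Section 7.1]{DFRV}, as well as nondifferentiable ones such as $\Psi(a)=|a|$.

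\subsection{The heat equation with reflection}\label{reflected}

Keep $H$ and $A$, and let $z\ge0$ be continuous with $z(0)=z(1)=0$. For bounded Borel $B$, consider
\begin{equation}\label{NP}
\partial_tX=\partial_\sigma^2X+B(t,X_t)+\dot W+\eta,\qquad X\ge0,\qquad\int X\,d\eta=0,\qquad X_0=z,
\end{equation}
in the sense of Nualart and Pardoux \cite{NP}. Thus $X$ is adapted, continuous in $(t,\sigma)$ and zero at $\sigma=0,1$, and $\eta$ is a nonnegative Radon measure on $[0,T]\times(0,1)$.

It is shown in \cite{NP} that the equation with $B=0$ can be solved path by path. For each noise path with continuous stochastic convolution it has exactly one solution. This solution is the monotone limit, as $\alpha\to0$, of the solutions of the equations in which $\eta$ is replaced by $\alpha^{-1}X^-$. The latter are our paths $Z^\alpha$ for the function $V$ which is $0$ on $\{x\ge0\}$ and $+\infty$ elsewhere.

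A solution of \eqref{NP} exists by Girsanov's theorem. Any solution solves the equation with $B=0$ and noise $\tW$, whose stochastic convolution is continuous by Lemma \ref{girsanov}(ii). Hence $Z^\alpha_t(z,\tW)\to X_t$ in $H$, and Lemma \ref{galerkin} gives \eqref{conv}. By Proposition \ref{criterion} and the coin argument of Section \ref{proof}, \eqref{NP} has a pathwise unique strong solution.

\subsection{Drifts in finite dimensions, and optimality}\label{finite}

Theorem \ref{main}(b), with $H=\R^d$, $A=-I$ and $B(t,x)=b(t,x)+x$, gives the following.

\begin{corollary}
Let $b\colon[0,T]\times\R^d\to\R^d$ be any Borel function and $z\in\R^d$. Every weak solution of
\[
dX_t=b(t,X_t)\,dt+dW_t,\qquad X_0=z,
\]
with $\int_0^T|b(t,X_t)|^2dt<\infty$ a.s.\ is strong. Pathwise uniqueness holds among such solutions.
\end{corollary}

A classical example shows that the exponent $2$ cannot be replaced by any $p\in[1,2)$. Take $d=1$, $z=0$ and $b(x)=x^{-1}1_{\{x\ne0\}}$. One solution is the three-dimensional Bessel process driven by $W$. Another is the negative of the Bessel process driven by $-W$. Both satisfy
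\[
\E\int_0^T|b(X_t)|^p\,dt=c_p\int_0^Tt^{-p/2}\,dt<\infty .
\]
The same example works in every $H$, with $B(x)=(\lambda_1x^1+b(x^1))e_1$.

The first assertion of the corollary also fails for $p<2$. Luo and Zhao \cite{LZ} construct, for each $d\ge2$, a drift $b(t,x)=t^{-1/2}b_0(x/\sqrt t)$ with $b_0$ smooth and compactly supported, for which the equation started at $0$ has a weak solution but no strong one.

\end{document}
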